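\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{{}\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\un}{\mathbf{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gap}{Gap}

\begin{document}

\title[Optimal mean-field approximation]{Optimal mean-field approximation for qudit systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brand\~ao and Harrow showed that product states approximate the ground energy of a $2$-local Hamiltonian on a $D$-regular graph to within $O(D^{-1/3})$ per term. We prove that the worst-case error has order exactly $D^{-1/2}$, on every $D$-regular graph and in every fixed local dimension. The same optimal rate holds for $k$-local Hamiltonians, with $D$ replaced by the ratio of degree to codegree. For $2$-local and dense $k$-local Hamiltonians it also holds for the free energy, uniformly in the temperature. We pass to commuting variables by measuring each qudit, and return to product states by conditional expectation. Consequences include de Finetti theorems without symmetry and a restriction on quantum PCP constructions.
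\end{abstract}

\maketitle

\section{Quantum mean-field inequalities}
\label{sec:intro}

Let
\[
H=\sum_{e}h_e\in M_K(\C)^{\otimes n},
\]
where $e$ runs over subsets of $[n]=\{1,\dots,n\}$ of size at most $k$, and $h_e$ is a Hermitian operator on the qudits in $e$. The free energy of $H$ at inverse temperature $0<\beta\le\infty$ is the minimum of
\[
F_\beta(\rho)=\tr[H\rho]-\beta^{-1}S(\rho)
\]
over all states $\rho$. For $\beta=\infty$ this is the ground energy. The mean-field approximation restricts the minimum to product states, and a mean-field inequality is an upper bound for
\begin{equation}\label{eq:gap}
\Gap_\beta(H):=\min_{\pi=\pi_1\otimes\dots\otimes\pi_n}F_\beta(\pi)-\min_\rho F_\beta(\rho)\ \ge\ 0 .
\end{equation}
We write $\Gap=\Gap_\infty$.

For classical spins $\Gap(H)=0$, and the problem is one of positive temperature. For the Ising model with coupling matrix $J$, the works \cite{BM17,JKR19,Eld20} were followed by Augeri's bound $\Gap_\beta=O(\sqrt n\,\|J\|_2)$, where $\|J\|_2$ is the Hilbert--Schmidt norm \cite{Aug21}.

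In a quantum system the error persists at zero temperature, where it measures how much energy entanglement can gain. One expects this gain to be relatively small when every site has many neighbours. To make that precise we use the following quantity.

\begin{definition}
Let $\cE$ be a family of $k$-element subsets of $[n]$, with $k\ge2$. Put
\[
\eps_K(\cE):=\sup\Big\{\frac{\Gap(H)}{|\cE|}\ :\ H=\sum_{e\in\cE}h_e,\ \ \|h_e\|_\op\le1\Big\}.
\]
We call $\cE$ \emph{$(D,\Delta)$-regular} if each site lies in exactly $D\ge1$ members of $\cE$, and each pair of sites lies in either $0$ or $\Delta$ members.
\end{definition}

A $D$-regular graph is $(D,1)$-regular, as is a $D$-regular linear hypergraph. The complete hypergraph has $\Delta/D=(k-1)/(n-1)$. The basic result on $\eps_K$ is the following.

\begin{theorem}[Brand\~ao--Harrow \cite{BH16}]\label{thm:BH}
For every $D$-regular graph $\cE$,
\[
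\eps_K(\cE)\le 12\Big(\frac{K^2\log K}{D}\Big)^{1/3}.
\]
\end{theorem}

This theorem justifies mean-field theory without any symmetry assumption, and it is one of the main known constraints on the quantum PCP conjecture. Bergamaschi \cite{Ber23} extended the method to the free energy and obtained an error of order $n^{(k-1)/3}m^{2/3}$ for $m$ terms of bounded norm. For $k\ge3$ that is useful only in the dense range $m\gg n^{k-1}$. See also \cite{GK12} for dense Hamiltonians and \cite{AE15} for commuting ones. These are the best earlier bounds known to us. They leave open the true rate of convergence, even for qubits on a graph. The exponent $1/3$ comes from a compromise: measuring a fraction $t$ of the qudits reduces the correlations among the others to $(tD)^{-1/2}$, but it spoils a fraction $t$ of the terms.

Here we determine the rate. Our passage to commuting variables resembles the reduction with which Slote, Volberg and Zhang \cite{SVZ24}, following \cite{VZ23}, proved the Bohnenblust--Hille inequality for qudits. They test an operator against product states built from eigenprojections of Gell-Mann or Heisenberg--Weyl matrices. This turns the operator into a scalar polynomial of the same degree, to which a commutative inequality applies. Each site damps the coefficients by a fixed factor, equal to $(K+1)^{-1}$ in the prime Heisenberg--Weyl case. Applied directly to energies, such a reduction gives multiplicative comparisons like those of \cite{Lie73,BGKT19}.

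To obtain an additive error we measure each qudit and undo the analogous damping on the commutative side. This gives random matrices $Y_1,\dots,Y_n$ whose tensor product has expectation exactly $\rho$, although they are not positive. We then replace each $Y_i$ by its conditional expectation given some of the \emph{other} variables. That conditional expectation is a genuine state, so no damping is needed. Since no site is conditioned on its own outcome, no term is spoiled either.

\subsection{Main results for the ground energy}

For $i\ne j$ put $w_{ij}=\sum_{e\supset\{i,j\}}\|h_e\|_\op$, and let
\[
W(H):=\sum_{i=1}^n\Big(\sum_{j\ne i}w_{ij}^2\Big)^{1/2}.
\]
One-site terms do not enter $W(H)$ and may be arbitrarily large.

\begin{theorem}[Mean-field inequality, $k$-local case]\label{thm:klocal}
Fix $k,K\ge2$. For all $n$ and every $k$-local Hamiltonian $H\in M_K(\C)^{\otimes n}$,
\[
\Gap(H)\le C(k,K)\,W(H),\qquad C(k,K):=(5K)^{k-1}\sqrt{\log K}.
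\]
\end{theorem}

The resulting rate is optimal on each regular hypergraph separately.

\begin{theorem}[The optimal rate]\label{thm:rate}
For every $(D,\Delta)$-regular $k$-uniform hypergraph $\cE$ and every $K\ge2$,
\[
\frac{1}{100\sqrt{k-1}}\sqrt{\frac{\Delta}{D}}\ \le\ \eps_K(\cE)\ \le\ k^{3/2}C(k,K)\sqrt{\frac{\Delta}{D}}\,.
\]
For the upper bound it is enough that each pair lies in at most $\Delta$ members of $\cE$.
\end{theorem}

Thus the exponent in Theorem \ref{thm:BH} should be $1/2$. Theorem \ref{thm:rate} also covers hypergraphs with only $O(n)$ edges. Theorem \ref{thm:klocal} is proved in Section \ref{sec:klocal}, and Theorem \ref{thm:rate} in Section \ref{sec:rate}.

For two-body interactions we can identify the best constant. Let $M_1,\dots,M_{K^2-1}$ be the traceless Gell-Mann matrices, normalized by $\tr[M_\alpha M_\gamma]=K\delta_{\alpha\gamma}$. Up to one-site terms, a $2$-local Hamiltonian has the form $\frac12\sum_{i\ne j}\sum_{\alpha,\gamma}J_{i\alpha,j\gamma}M_\alpha^{(i)}M_\gamma^{(j)}$, where $J$ is real symmetric with zero diagonal blocks.

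\begin{theorem}[Mean-field inequality, $2$-local case]\label{thm:two}
Every $2$-local Hamiltonian satisfies
\[
\Gap(H)\le\tfrac12\min\big\{\sqrt{K-1}\;W(H),\ K\|J\|_1\big\},
\]
where $\|J\|_1$ is the trace norm. In particular, on a $D$-regular graph
\[
\eps_K(\cE)\le\sqrt{\frac{K-1}{D}}\,,
\]
with equality for the complete graph on $K$ vertices.
\end{theorem}

So the approximation is accurate as soon as $D\gg K$, and it can fail completely at $D=K-1$. Theorem \ref{thm:BH} requires $D\gg K^2\log K$. The proof of Theorem \ref{thm:two}, in Section \ref{sec:two}, expands the ground state around a product vector of maximal overlap. We borrow this device from the ``argmax rounding'' that Jeronimo, Wu and Xu \cite{JWX26} used for permutation-symmetric states. It is not used in the other upper bounds.

\subsection{Main results for the free energy}

Let $\partial\cE$ be the family of $(k-1)$-element sets that are contained in some member of $\cE$.

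\begin{theorem}[Mean-field inequality at all temperatures]\label{thm:free}
Let $H=\sum_ih_i+\sum_{e\in\cE}h_e$, where $\cE$ is $k$-uniform. For every $0<\beta\le\infty$,
\begin{equation}\label{eq:freek}
\Gap_\beta(H)\le5k^{3/2}\Big(K\log K\cdot|\partial\cE|\sum_{e\in\cE}\|h_e\|_\op^2\Big)^{1/2}.
\end{equation}
If $k=2$, then moreover
\begin{equation}\label{eq:free2}
\Gap_\beta(H)\le5\sqrt{K\log K}\ \sum_{j=1}^n\Big(\sum_{i<j}\|h_{ij}\|_\op^2\Big)^{1/2}.
\end{equation}
\end{theorem}

Inequality \eqref{eq:free2} is a quantum version of Augeri's bound. On a $D$-regular graph with $\|h_{ij}\|_\op\le1$ it gives an error of $5\sqrt{2K\log K/D}$ per term. Inequality \eqref{eq:freek} replaces $n^{(k-1)/3}m^{2/3}$ by $n^{(k-1)/2}m^{1/2}$. By Theorem \ref{thm:rate}, these rates are the best possible among bounds uniform in $\beta$, for regular graphs and for complete hypergraphs. The proof is in Section \ref{sec:free}.

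Three things are not settled here: the best dependence on $K$ when $D\gg K$, the best dependence on $k$, and the optimal temperature-independent bound on sparse hypergraphs with $k\ge3$.

\subsection{Applications}

The proofs of Theorems \ref{thm:klocal} and \ref{thm:free} round an arbitrary state to a separable state, without reference to $H$. They therefore give de Finetti theorems that need no permutation symmetry. Theorem \ref{thm:rate} also places the approximation of the ground energy within $O(\sqrt{\Delta/D})$ per term in $\mathsf{NP}$, for every fixed $k$ and $K$. Both consequences are stated in Section \ref{sec:app}.

\bigskip

\noindent\textbf{Notation.} Logarithms are natural and $S(\rho)=-\tr[\rho\log\rho]$. The Schatten norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are not normalized. The marginal of $\rho$ on a set $T$ of sites is $\rho_T$. Inner products are conjugate-linear in the first entry.

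\section{The ground energy of $k$-local Hamiltonians}
\label{sec:klocal}

This section contains the reduction to commuting variables and the proof of Theorem \ref{thm:klocal}.

Fix finitely many rank-one projections $P_x$ on $\C^K$ and probabilities $q_x$ such that
\begin{equation}\label{eq:design}
\sum_xq_xP_x^{\otimes \ell}=\frac{1}{K(K+1)\cdots(K+\ell-1)}\sum_{\tau\in S_\ell}V_\tau,\qquad \ell=1,2,3,
\end{equation}
where $V_\tau$ permutes the tensor factors. The right side is the Haar average of $P^{\otimes \ell}$. Such a family exists by Carath\'eodory's theorem for $\ell=3$, and partial traces give $\ell=1,2$. For $K=2$ the six Pauli eigenprojections will do. The present section uses only $\ell\le2$, so for prime $K$ one may take the Heisenberg--Weyl eigenprojections of \cite{SVZ24}.

Define
\[
Q_x=Kq_xP_x,\qquad Y(x)=(K+1)P_x-\un .
\]
Then $\sum_xQ_x=\un$, $\tr Y(x)=1$ and $\|Y(x)\|_1=2K-1$. The matrices $Y(x)$ are also familiar as the snapshots of classical shadows \cite{HKP20}.

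Given a state $\rho$ on $n$ qudits, let $X=(X_1,\dots,X_n)$ have the law
\[
\Pr[X=x]=\tr\big[\rho\cdot Q_{x_1}\otimes\dots\otimes Q_{x_n}\big].
\]
Put $Y_i=Y(X_i)$ and $Y_T=\bigotimes_{i\in T}Y_i$. For disjoint $A,T\subset[n]$ define
\[
\rho_T^A:=\E[\,Y_T\mid X_A\,].
\]

\begin{lemma}\label{lem:reduction}
The matrix $\rho_T^A$ is the state of the qudits in $T$ after the outcomes $X_A$ have been observed. In particular it is a density matrix, and $\E Y_T=\rho_T$.
\end{lemma}

\begin{proof}
For $B\in M_K(\C)$, the case $\ell=2$ of \eqref{eq:design} gives
\[
\sum_x\tr[Q_xB]\,P_x=\frac{B+\tr[B]\,\un}{K+1},
\]
and hence
\begin{equation}\label{eq:invert}
\sum_x\tr[Q_xB]\,Y(x)=B .
\end{equation}
Fix $x_A$ and let $B=\tr_{[n]\setminus T}[\rho\cdot\bigotimes_{i\in A}Q_{x_i}]$. This matrix is positive and has trace $\Pr[X_A=x_A]$. Also $\Pr[X_A=x_A,X_T=x_T]=\tr[B\bigotimes_{i\in T}Q_{x_i}]$. Applying \eqref{eq:invert} in each tensor factor of $T$ shows that $\rho_T^A=B/\tr B$.
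\end{proof}

For $A\not\ni i$ let $s_i(A)=\E S(\rho_i^A)\in[0,\log K]$. If $A\subset B\not\ni i$, then $\rho_i^A=\E[\rho_i^B\mid X_A]$. So $s_i(A)-s_i(B)$ is the expected relative entropy of $\rho_i^B$ with respect to $\rho_i^A$, and Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\E\|\rho_i^B-\rho_i^A\|_1^2\le2\big(s_i(A)-s_i(B)\big).
\end{equation}

We now describe the rounding. Independently of $X$, choose $t$ uniformly in $[\frac13,\frac23]$, and let $R\subset[n]$ contain each site independently with probability $t$. Set
\begin{equation}\label{eq:cavity}
r_i:=\rho_i^{R\setminus\{i\}},\qquad \widetilde\rho:=\E\,r_1\otimes\dots\otimes r_n .
\end{equation}
By Lemma \ref{lem:reduction}, $\widetilde\rho$ is a mixture of product states and $\widetilde\rho_i=\rho_i$ for all $i$. Its error will be controlled by the numbers
\[
\gamma_{ij}:=\E g_{ij}(R\setminus\{i,j\}),\qquad\text{where}\quad g_{ij}(A):=s_i(A)-s_i(A\cup\{j\})\ge0 .
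\]
The next lemma is a form of the pinning argument of \cite{Mon08,RT12}, which also underlies \cite{BH16}.

\begin{lemma}\label{lem:budget}
For every $i$ we have $\sum_{j\ne i}\gamma_{ij}\le3\log K$.
\end{lemma}

\begin{proof}
Let $\E_t$ denote expectation over $R$ with $t$ fixed, and put $\varphi(t)=\E_ts_i(R\setminus\{i\})$. Differentiating in the inclusion probability of each site gives
\[
\varphi'(t)=-\sum_{j\ne i}\E\nolimits_t\, g_{ij}(R\setminus\{i,j\}).
\]
Therefore $\sum_{j\neq i}\gamma_{ij}=3\big(\varphi(\tfrac13)-\varphi(\tfrac23)\big)\le3\log K$.
\end{proof}

\begin{lemma}\label{lem:local}
If $2\le|e|\le k$, then
\[
\|\rho_e-\widetilde\rho_e\|_1\le\sqrt{2\cdot3^{k-2}}\,(2K)^{k-1}\sum_{i\in e}\ \sum_{j\in e\setminus\{i\}}\sqrt{\gamma_{ij}}\,.
\]
\end{lemma}

\begin{proof}
Put $A=R\setminus e$ and $\omega=\rho_e^A$, so that $\E\omega=\rho_e$. For $i\in e$ write $T=e\setminus\{i\}$ and
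\[
\delta_i:=\E\|\rho_i^{A\cup T}-\rho_i^A\|_1 .
\]
Conditioning first on $X_{A\cup T}$, we get
\[
\omega-\omega_i\otimes\omega_T=\E\big[(\rho_i^{A\cup T}-\rho_i^A)\otimes Y_T\ \big|\ R,X_A\big].
\]
Hence $\E\|\omega-\omega_i\otimes\omega_T\|_1\le(2K-1)^{k-1}\delta_i$. By contractivity of the partial trace, the same bound holds when $T$ is replaced on the left by any of its subsets. Splitting off the sites of $e$ one at a time yields
\begin{equation}\label{eq:split}
\E\Big\|\omega-\bigotimes_{i\in e}\omega_i\Big\|_1\le(2K-1)^{k-1}\sum_{i\in e}\delta_i .
\end{equation}

Next, $A\subset R\setminus\{i\}\subset A\cup T$. So $r_i-\omega_i$ is a conditional expectation of $\rho_i^{A\cup T}-\rho_i^A$, and $\E\|r_i-\omega_i\|_1\le\delta_i$. Since all the $r_i$ and $\omega_i$ are states,
\begin{equation}\label{eq:swap}
\E\Big\|\bigotimes_{i\in e}r_i-\bigotimes_{i\in e}\omega_i\Big\|_1\le\sum_{i\in e}\delta_i .
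\end{equation}
Adding \eqref{eq:split} and \eqref{eq:swap} gives $\|\rho_e-\widetilde\rho_e\|_1\le(2K)^{k-1}\sum_{i\in e}\delta_i$.

It remains to estimate $\delta_i$. Let $T_{<j}=\{l\in T:l<j\}$. By \eqref{eq:pinsker} and telescoping,
\[
\delta_i^2\le2\E\big[s_i(A)-s_i(A\cup T)\big]=2\sum_{j\in T}\E g_{ij}(A\cup T_{<j}).
\]
Given $t$, the event $R\cap(T\setminus\{j\})=T_{<j}$ is independent of $A$ and has probability at least $3^{-(k-2)}$. On this event $R\setminus\{i,j\}=A\cup T_{<j}$. As $g_{ij}\ge0$, it follows that $\E g_{ij}(A\cup T_{<j})\le3^{k-2}\gamma_{ij}$. Thus $\delta_i\le\sqrt{2\cdot3^{k-2}}\sum_{j\in T}\sqrt{\gamma_{ij}}$.
\end{proof}

The two lemmas now combine to give the theorem.

\begin{proof}[Proof of Theorem \ref{thm:klocal}]
One-site terms have the same expectation in $\rho$ and $\widetilde\rho$. By Lemma \ref{lem:local},
\[
|\tr[H(\rho-\widetilde\rho)]|\le\sqrt{2\cdot3^{k-2}}\,(2K)^{k-1}\sum_i\sum_{j\ne i}w_{ij}\sqrt{\gamma_{ij}}\,.
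\]
Apply Cauchy--Schwarz in $j$ and Lemma \ref{lem:budget}. Since $\sqrt2\,(2\sqrt3)^{k-1}\le5^{k-1}$, we obtain
\begin{equation}\label{eq:allH}
|\tr[H(\rho-\widetilde\rho)]|\le C(k,K)\,W(H)
\end{equation}
for every state $\rho$ and every $k$-local $H$. Take $\rho$ to be a ground state. Some product state in the mixture \eqref{eq:cavity} has energy at most $\tr[H\widetilde\rho]$, and the theorem follows.
\end{proof}

\section{The free energy}
\label{sec:free}

The rounding \eqref{eq:cavity} may lose entropy. To prove Theorem \ref{thm:free} we condition each site on its predecessors instead, in the spirit of the coordinate-by-coordinate transport arguments of \cite{Aug21}. We also need a sharper link between entropy and correlation, which rests on the third moment in \eqref{eq:design}.

\begin{lemma}\label{lem:bessel}
Let $\omega$ be a state on $\C^K$, let $p_x=\tr[Q_x\omega]$, and let $G_x$ be complex matrices of a common size. Then
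\[
\Big\|\sum_xp_x\,(Y(x)-\omega)\otimes G_x\Big\|_2^2\le3\sum_xp_x\|G_x\|_2^2 .
\]
\end{lemma}

\begin{proof}
If $B$ is Hermitian and traceless, then \eqref{eq:design} with $\ell=3$ gives the computation of \cite{HKP20},
\[
\sum_xp_x\tr[Y(x)B]^2=\frac{K+1}{K+2}\big(\tr[B^2]+2\tr[\omega B^2]\big)\le3\|B\|_2^2 .
\]
By \eqref{eq:invert}, $Y(x)-\omega$ is the centered version of $Y(x)$, and it is traceless. Separating the traceless part of $B$, and then its real and imaginary parts, we find
\[
\sum_xp_x\big|\tr[(Y(x)-\omega)B]\big|^2\le3\|B\|_2^2\qquad\text{for all }B\in M_K(\C).
\]
By duality and Cauchy--Schwarz, $\|\sum_xp_xg_x(Y(x)-\omega)\|_2^2\le3\sum_xp_x|g_x|^2$ for scalars $g_x$. Sum this over the entries of $G_x$.
\end{proof}

\begin{lemma}\label{lem:oneside}
Let $\omega$ be a state on $\C^K\otimes\C^N$ with marginals $\omega'$ and $\omega''$. Suppose that measuring $\{Q_x\}$ on the first factor gives $x$ with probability $p_x$ and leaves the state $\omega_x$ on the second. Put $\chi=S(\omega'')-\sum_xp_xS(\omega_x)$. Then
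\[
\|\omega-\omega'\otimes\omega''\|_1\le5\sqrt{K\chi}\,.
\]
\end{lemma}

\begin{proof}
Let $G_x=\sqrt{\omega_x}-\sqrt{\omega''}$. Jensen's inequality in the eigenbases of the two states gives
\[
\tr[\omega_x(\log\omega_x-\log\omega'')]\ge-2\log\tr\big[\sqrt{\omega_x}\sqrt{\omega''}\big]\ge2-2\tr\big[\sqrt{\omega_x}\sqrt{\omega''}\big]=\|G_x\|_2^2 .
\]
Averaging over $x$, we get $\sum_xp_x\|G_x\|_2^2\le\chi$.

By \eqref{eq:invert}, $\omega=\sum_xp_xY(x)\otimes\omega_x$ and $\omega'=\sum_xp_xY(x)$. Hence
\[
\omega-\omega'\otimes\omega''=\sum_xp_x(Y(x)-\omega')\otimes(\omega_x-\omega'').
\]
Now $\omega_x-\omega''=G_x\sqrt{\omega''}+\sqrt{\omega''}G_x+G_x^2$. With $Z=\sum_xp_x(Y(x)-\omega')\otimes G_x$, this gives
\[
\omega-\omega'\otimes\omega''=Z\,(\un\otimes\sqrt{\omega''})+(\un\otimes\sqrt{\omega''})\,Z+\sum_xp_x(Y(x)-\omega')\otimes G_x^2 .
\]
Lemma \ref{lem:bessel} shows that $\|Z\|_2\le\sqrt{3\chi}$. Also $\|\un\otimes\sqrt{\omega''}\|_2=\sqrt K$ and $\|Y(x)-\omega'\|_1\le2K$. With $u=\sqrt{K\chi}$, H\"older's inequality yields
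\[
\|\omega-\omega'\otimes\omega''\|_1\le2\sqrt3\,u+2u^2 .
\]
This is at most $5u$ when $u\le2/5$. For larger $u$ use the trivial bound $2$.
\end{proof}

For a state $\rho$, define in the notation of Section \ref{sec:klocal}
\begin{equation}\label{eq:sequential}
\pi_j:=\rho_j^{[j-1]},\qquad\pi:=\pi_1\otimes\dots\otimes\pi_n,\qquad\overline\rho:=\E\pi .
\end{equation}

\begin{proposition}\label{prop:seq}
We have $\overline\rho_j=\rho_j$ for all $j$, and $\E S(\pi)\ge S(\rho)$. For every $j$ and every $k$-uniform family $\cE$,
\begin{align}
\sum_{i<j}\|\rho_{ij}-\overline\rho_{ij}\|_1^2&\le25\,K\log K,\label{eq:column}\\
\sum_{e\in\cE}\|\rho_e-\overline\rho_e\|_1^2&\le25\,k^3\,|\partial\cE|\,K\log K.\label{eq:shadow}
\end{align}
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:reduction}. By strong subadditivity \cite{LR73}, measuring the conditioning system cannot decrease a conditional entropy. So
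\[
S(\rho_{[j]})-S(\rho_{[j-1]})\le\E S(\pi_j),
\]
and summing over $j$ gives $S(\rho)\le\E S(\pi)$.

For a nonempty set $T$ and $i<\min T$, let
\[
C_{i,T}:=\rho^{[i-1]}_{\{i\}\cup T}-\pi_i\otimes\rho_T^{[i-1]}=\E\big[(Y_i-\pi_i)\otimes Y_T\mid X_{[i-1]}\big],
\]
and put $\eta(i,T)=\E\|C_{i,T}\|_1$. Apply Lemma \ref{lem:oneside} conditionally on $X_{[i-1]}$, and then Jensen's inequality:
\[
\eta(i,T)^2\le25K\big(\E S(\rho_T^{[i-1]})-\E S(\rho_T^{[i]})\big).
\]
The right side telescopes in $i$, so
\begin{equation}\label{eq:telescope}
\sum_{i<\min T}\eta(i,T)^2\le25K\,|T|\log K .
\end{equation}

For $i\in e$, let $e_{<i}$ and $e_{>i}$ be the parts of $e$ before and after $i$. Then
\[
Y_e-\bigotimes_{i\in e}\pi_i=\sum_{i\in e}\Big(\bigotimes_{l\in e_{<i}}\pi_l\Big)\otimes(Y_i-\pi_i)\otimes Y_{e_{>i}} .
\]
Condition the $i$-th summand on $X_{[i-1]}$. Its first factor is then a fixed state. The remaining factors have conditional mean $C_{i,e_{>i}}$, or $0$ if $i=\max e$. Therefore
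\begin{equation}\label{eq:hybrid}
\|\rho_e-\overline\rho_e\|_1\le\sum_{i\in e,\ i<\max e}\eta(i,e_{>i}).
\end{equation}
For $|e|=2$, inequalities \eqref{eq:telescope} and \eqref{eq:hybrid} give \eqref{eq:column}.

In general, a pair $(e,i)$ in \eqref{eq:hybrid} is determined by three data: the set $f=e\setminus\{i\}\in\partial\cE$, the number $s=|e_{>i}|\in\{1,\dots,k-1\}$, and $i$. The set $e_{>i}$ consists of the $s$ largest elements of $f$. By Cauchy--Schwarz and \eqref{eq:telescope},
\[
\sum_{e\in\cE}\|\rho_e-\overline\rho_e\|_1^2\le(k-1)\,|\partial\cE|\sum_{s=1}^{k-1}25Ks\log K,
\]
which implies \eqref{eq:shadow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\rho$ minimize $F_\beta$, and let $\pi$ be the random product state \eqref{eq:sequential}. Because $\E S(\pi)\ge S(\rho)$ and the one-site marginals agree,
\[
\Gap_\beta(H)\le\E F_\beta(\pi)-F_\beta(\rho)\le\tr[H(\overline\rho-\rho)]\le\sum_{e\in\cE}\|h_e\|_\op\|\rho_e-\overline\rho_e\|_1 .
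\]
Cauchy--Schwarz with \eqref{eq:shadow} gives \eqref{eq:freek}. Cauchy--Schwarz for each fixed $j$, with \eqref{eq:column}, gives \eqref{eq:free2}.
\end{proof}

\section{Sharp estimates}
\label{sec:sharp}

\subsection{The best constant for graphs}
\label{sec:two}

Here we use a different scalar polynomial, the overlap of a ground state with product vectors. As in \cite{JWX26}, we examine it at a maximum.

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\psi$ be a unit ground state vector with energy $E_0$. Choose unit vectors $v_i\in\C^K$ so that $v=v_1\otimes\dots\otimes v_n$ maximizes $|\langle\psi,v\rangle|$. The maximum is positive. Fix an orthonormal basis $(b_{ia})_{a=1}^{K-1}$ of each $v_i^\perp$, and for $z=(z_{ia})\in\C^{n(K-1)}$ put
\[
f(z)=\frac{1}{\langle\psi,v\rangle}\Big\langle\psi,\bigotimes_{i=1}^n\Big(v_i+\sum_az_{ia}b_{ia}\Big)\Big\rangle=1+L(z)+\tfrac12z^{\mathsf T}\Psi z+O(|z|^3).
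\]
Here $L$ is linear, and $\Psi$ is complex symmetric with zero diagonal blocks. By the choice of $v$,
\[
|f(z)|^2\le\prod_i\Big(1+\sum_a|z_{ia}|^2\Big).
\]
The first-order terms force $L=0$. The second-order terms give $\operatorname{Re}(z^{\mathsf T}\Psi z)\le|z|^2$. Multiplying $z$ by a phase, we get $|z^{\mathsf T}\Psi z|\le|z|^2$. Polarization and the parallelogram law then show that $\|\Psi\|_\op\le1$.

Let $U$ be the complex symmetric matrix with zero diagonal blocks and
\[
U_{ia,jc}=\langle b_{ia}\otimes b_{jc},\,h_{ij}(v_i\otimes v_j)\rangle\qquad(i<j).
\]
Expand $Hv$ in the product basis formed from the $v_i$ and $b_{ia}$. The coefficient of $v$ is $\langle v,Hv\rangle$. The basis vectors that differ from $v$ at one site are orthogonal to $\psi$, because $L=0$. Those that differ at two sites have coefficients $U_{ia,jc}$, and no others occur. Hence
\[
E_0=\frac{\langle\psi,Hv\rangle}{\langle\psi,v\rangle}=\langle v,Hv\rangle+\tfrac12\tr[U\Psi],
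\qquad\text{so}\qquad\Gap(H)\le\tfrac12\|U\|_1 .
\]

The $i$-th block row of $U$ has rank at most $K-1$ and Hilbert--Schmidt norm at most $(\sum_jw_{ij}^2)^{1/2}$. Summing the trace norms of the block rows gives $\|U\|_1\le\sqrt{K-1}\,W(H)$.

For the second estimate, note that one-site terms do not contribute to $U$. So $U=BJB^{\mathsf T}$, where $B$ is block diagonal with entries $B_{ia,i\alpha}=\langle b_{ia},M_\alpha v_i\rangle$. For a rank-one projection $P$ we have $\sum_\alpha M_\alpha PM_\alpha=K\un-P$. Thus $BB^\dagger=K\un$ and $\|U\|_1\le K\|J\|_1$.

On a $D$-regular graph with $\|h_{ij}\|_\op\le1$ we have $W(H)\le n\sqrt D=2|\cE|/\sqrt D$, which gives the bound on $\eps_K(\cE)$. Finally, take the complete graph on $K$ vertices and let each $h_{ij}$ be the swap. The totally antisymmetric vector has energy $-|\cE|$. Every product state has energy $\sum_{i<j}\tr[\pi_i\pi_j]\ge0$. So $\eps_K(\cE)\ge1=\sqrt{(K-1)/D}$.
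\end{proof}

\subsection{Optimality of the rate}
\label{sec:rate}

We use the following theorem of Marcus, Spielman and Srivastava \cite{MSS15}, combined with the Heilmann--Lieb bound on the roots of the matching polynomial \cite{HL72}. \emph{Every graph of maximum degree at most $D$ has a signing of its edges for which all eigenvalues of the signed adjacency matrix are at most $2\sqrt D$.}

\begin{lemma}\label{lem:lower}
Every $D$-regular graph $G$ satisfies $\eps_K(G)\ge1/(100\sqrt D)$ for all $K\ge2$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices on the span of two basis vectors $e_0,e_1\in\C^K$, extended by zero, with $\sigma_3e_0=e_0$. Choose a partition $[n]=V_1\cup V_2$ for which the set $G'$ of crossing edges has $|G'|\ge|G|/2$. Let $d_j\le D$ be the degrees in $G'$, and let $s_{ij}=\pm1$ be a signing of $G'$ as above. Write each edge of $G'$ as $ij$ with $i\in V_1$ and $j\in V_2$, and put
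\[
H=-2\sqrt D\sum_{j=1}^n\sigma_3^{(j)}-\sum_{ij\in G'}s_{ij}\,\sigma_1^{(i)}\sigma_2^{(j)} .
\]
Distribute the field at each vertex evenly over its $D$ edges in $G$. This writes $H$ as a sum over $G$ of terms of norm at most $4/\sqrt D+1\le5$.

In a product state, the expectations $(x_i,y_i,z_i)$ of the three Pauli matrices at site $i$ lie in the unit ball. Let $\xi_i=x_i$ on $V_1$ and $\xi_i=y_i$ on $V_2$. By the choice of signs,
\[
\sum_{ij\in G'}s_{ij}\xi_i\xi_j\le\sqrt D\sum_i\xi_i^2\le\sqrt D\sum_i(1-z_i^2)\le2\sqrt D\sum_i(1-z_i).
\]
So every product state has energy at least $-2\sqrt D\,n$.

Now work inside the qubit subspaces, and consider the vector
\[
\psi=Ue_0^{\otimes n},\qquad U=\exp\Big(\frac{\mathrm i\theta}{2}\sum_{ij\in G'}s_{ij}\sigma_1^{(i)}\sigma_1^{(j)}\Big),\qquad\theta=\frac1{4\sqrt D}.
\]
The unitary $U$ commutes with every $\sigma_1^{(i)}$. For $a=2,3$,
\[
U^\dagger\sigma_a^{(j)}U=\sigma_a^{(j)}\prod_{l\sim j}\big(\cos\theta+\mathrm i\,s_{lj}\sin\theta\ \sigma_1^{(l)}\sigma_1^{(j)}\big),
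\]
where $l$ runs over the neighbours of $j$ in $G'$. Expand the product and keep the terms that flip no qubit. This gives
\[
\langle\psi,\sigma_3^{(j)}\psi\rangle=\cos^{d_j}\theta,\qquad
\langle\psi,\sigma_1^{(i)}\sigma_2^{(j)}\psi\rangle=s_{ij}\sin\theta\cos^{d_j-1}\theta\quad(ij\in G').
\]
Since $\cos^d\theta\ge1-d\theta^2/2$ and $\sum_jd_j=2|G'|$,
\begin{align*}
\Gap(H)&\ge-2\sqrt D\,n-\langle\psi,H\psi\rangle
\ge|G'|\Big(\sin\theta\,\big(1-\tfrac12D\theta^2\big)-2\sqrt D\,\theta^2\Big)\\
&\ge|G'|\,\theta\,\Big(\frac{95}{96}\cdot\frac{31}{32}-\frac12\Big)\ge\frac{|G|}{20\sqrt D}\,.
\end{align*}
Dividing $H$ by $5$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Suppose $\|h_e\|_\op\le1$ for all $e\in\cE$. Then $w_{ij}\le\Delta$ and $\sum_jw_{ij}\le(k-1)D$. As $|\cE|=nD/k$,
\begin{equation}\label{eq:Wregular}
W(H)\le n\sqrt{(k-1)D\Delta}\le k^{3/2}\,|\cE|\sqrt{\Delta/D}\,.
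\end{equation}
The upper bound follows from Theorem \ref{thm:klocal}.

For the lower bound, let $G$ be the graph of pairs that lie in some member of $\cE$. It is regular of degree $(k-1)D/\Delta$, and $|G|=\binom k2|\cE|/\Delta$. Given terms $h_{ij}$ on $G$ of norm at most $1$, let $h_e$ be the average of $h_{ij}$ over the pairs in $e$. Then $\|h_e\|_\op\le1$ and
\[
\frac1{|\cE|}\sum_{e\in\cE}h_e=\frac1{|G|}\sum_{ij\in G}h_{ij}.
\]
Hence $\eps_K(\cE)\ge\eps_K(G)$, and Lemma \ref{lem:lower} applies.
\end{proof}

\section{Applications to de Finetti theorems and quantum PCP}
\label{sec:app}

Throughout this section $\cE$ is $k$-uniform, each site lies in exactly $D$ members of $\cE$, and each pair lies in at most $\Delta$. Put
\[
\kappa:=k^{3/2}C(k,K)\sqrt{\Delta/D}\,.
\]

Finite de Finetti theorems such as \cite{CKMR07} approximate the marginals of a permutation-invariant state by those of a separable state. Without invariance one can still approximate the marginals on average.

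\begin{corollary}[De Finetti theorem without symmetry]\label{cor:definetti}
For every state $\rho$ on $n$ qudits there is a fully separable state $\widetilde\rho$ with the same one-site marginals such that, simultaneously for all $\cE$ as above,
\[
\frac1{|\cE|}\sum_{e\in\cE}\|\rho_e-\widetilde\rho_e\|_1\le\kappa .
\]
For fixed $k$ and $K$, the order $\sqrt{\Delta/D}$ cannot be improved on any $(D,\Delta)$-regular $\cE$.
\end{corollary}

\begin{proof}
Take $\widetilde\rho$ from \eqref{eq:cavity}, and let $h_e$ be the sign of $\rho_e-\widetilde\rho_e$. The bound follows from \eqref{eq:allH} and \eqref{eq:Wregular}. A bound of this form that holds for all $\rho$ is also an upper bound for $\eps_K(\cE)$, so optimality follows from Theorem \ref{thm:rate}.
\end{proof}

\begin{corollary}\label{cor:np}
Fix $k$ and $K$. Given $H=\sum_{e\in\cE}h_e$ with $\|h_e\|_\op\le1$ and a number $a$, the problem of deciding whether the ground energy is at most $a|\cE|$ or at least $(a+2\kappa)|\cE|$ lies in $\mathsf{NP}$.
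\end{corollary}

\begin{proof}
In the first case Theorem \ref{thm:rate} provides a product state of energy at most $(a+\kappa)|\cE|$. In the second case every state has energy at least $(a+2\kappa)|\cE|$. Since $\Delta/D\ge1/n$, it is enough to give each factor of the product state to $O(\log n)$ bits. The verifier then evaluates the energy term by term.
\end{proof}

Suppose that $\mathsf{QMA}\ne\mathsf{NP}$, and fix $k$, $K$ and a promise gap of $\epsilon$ per term. By Corollary \ref{cor:np}, the local Hamiltonian problem cannot be $\mathsf{QMA}$-hard on hypergraphs whose degree-to-codegree ratio exceeds $4k^3C(k,K)^2\epsilon^{-2}$. For $k=2$ and $\Delta=1$, the threshold given by Theorem \ref{thm:BH} is of order $K^2\epsilon^{-3}\log K$, and Theorem \ref{thm:two} lowers it to order $K\epsilon^{-2}$.

\begin{thebibliography}{CKMR07}

\bibitem[AE15]{AE15}
Dorit Aharonov and Lior Eldar.
\newblock The commuting local Hamiltonian problem on locally expanding graphs is approximable in NP.
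\newblock {\em Quantum Inf. Process.}, 14:83--101, 2015.

\bibitem[Aug21]{Aug21}
Fanny Augeri.
\newblock A transportation approach to the mean-field approximation.
\newblock {\em Probab. Theory Related Fields}, 180:1--32, 2021.

\bibitem[BM17]{BM17}
Anirban Basak and Sumit Mukherjee.
\newblock Universality of the mean-field for the Potts model.
\newblock {\em Probab. Theory Related Fields}, 168:557--600, 2017.

\bibitem[Ber23]{Ber23}
Thiago Bergamaschi.
\newblock Improved product-state approximation algorithms for quantum local Hamiltonians.
\newblock In {\em Proceedings of ICALP}, 2023.

\bibitem[BH16]{BH16}
Fernando G.~S.~L. Brand\~ao and Aram~W. Harrow.
\newblock Product-state approximations to quantum states.
\newblock {\em Commun. Math. Phys.}, 342:47--80, 2016. Conference version in STOC 2013.

\bibitem[BGKT19]{BGKT19}
Sergey Bravyi, David Gosset, Robert K\"onig, and Kristan Temme.
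\newblock Approximation algorithms for quantum many-body problems.
\newblock {\em J. Math. Phys.}, 60:032203, 2019.

\bibitem[CKMR07]{CKMR07}
Matthias Christandl, Robert K\"onig, Graeme Mitchison, and Renato Renner.
\newblock One-and-a-half quantum de Finetti theorems.
\newblock {\em Commun. Math. Phys.}, 273:473--498, 2007.

\bibitem[Eld20]{Eld20}
Ronen Eldan.
\newblock Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation.
\newblock {\em Probab. Theory Related Fields}, 176:737--755, 2020.

\bibitem[GK12]{GK12}
Sevag Gharibian and Julia Kempe.
\newblock Approximation algorithms for QMA-complete problems.
\newblock {\em SIAM J. Comput.}, 41:1028--1050, 2012.

\bibitem[HL72]{HL72}
Ole~J. Heilmann and Elliott~H. Lieb.
\newblock Theory of monomer-dimer systems.
\newblock {\em Commun. Math. Phys.}, 25:190--232, 1972.

\bibitem[HKP20]{HKP20}
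Hsin-Yuan Huang, Richard Kueng, and John Preskill.
\newblock Predicting many properties of a quantum system from very few measurements.
\newblock {\em Nature Physics}, 16:1050--1057, 2020.

\bibitem[JKR19]{JKR19}
Vishesh Jain, Frederic Koehler, and Andrej Risteski.
\newblock Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective.
\newblock In {\em Proceedings of STOC}, 2019.

\bibitem[JWX26]{JWX26}
Fernando Granha Jeronimo, Pei Wu, and Haochen Xu.
\newblock Optimal quantum de Finetti theorems via argmax rounding.
\newblock Preprint, 2026.

\bibitem[Lie73]{Lie73}
Elliott~H. Lieb.
\newblock The classical limit of quantum spin systems.
\newblock {\em Commun. Math. Phys.}, 31:327--340, 1973.

\bibitem[LR73]{LR73}
Elliott~H. Lieb and Mary~Beth Ruskai.
\newblock Proof of the strong subadditivity of quantum-mechanical entropy.
\newblock {\em J. Math. Phys.}, 14:1938--1941, 1973.

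\bibitem[MSS15]{MSS15}
Adam~W. Marcus, Daniel~A. Spielman, and Nikhil Srivastava.
\newblock Interlacing families I: Bipartite Ramanujan graphs of all degrees.
\newblock {\em Ann. of Math.}, 182:307--325, 2015.

\bibitem[Mon08]{Mon08}
Andrea Montanari.
\newblock Estimating random variables from random sparse observations.
\newblock {\em European Trans. Telecommun.}, 19:385--403, 2008.

\bibitem[RT12]{RT12}
Prasad Raghavendra and Ning Tan.
\newblock Approximating CSPs with global cardinality constraints using SDP hierarchies.
\newblock In {\em Proceedings of SODA}, 2012.

\bibitem[SVZ24]{SVZ24}
Joseph Slote, Alexander Volberg, and Haonan Zhang.
\newblock Noncommutative Bohnenblust--Hille inequality for qudit systems.
\newblock arXiv preprint, June 2024.

\bibitem[VZ23]{VZ23}
Alexander Volberg and Haonan Zhang.
\newblock Noncommutative Bohnenblust--Hille inequalities.
\newblock {\em Math. Ann.}, 2023.

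\end{thebibliography}

\end{document}
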